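\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\SL}{\mathbf{SL}}
\DeclareMathOperator{\GL}{\mathbf{GL}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\IA}{IA}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\Lat}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bb}{{\boldsymbol{\beta}}}

\begin{document}

\title[Cohomology of Chevalley groups in dimension at least three]{Infinite Dimensional Cohomology of Chevalley Groups over Rings of Dimension at Least Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

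\begin{abstract}
Let $\G$ be a simply connected simple Chevalley group of rank $r$. We prove that $H^r(\G(R);\Q)$ is infinite dimensional for every finitely generated commutative ring $R$ of Krull dimension at least three. In particular, $\SL_3(R)$ is never finitely presented in these dimensions. The same construction shows that the automorphism group of the free metabelian group of rank four is not finitely presented. We also answer a question of Bux and Wortman on rings of functions on curves.
\end{abstract}

\maketitle

\section{Introduction}

It follows from work of Nagao \cite{Na} that $\SL_2(\Z[t])$ is not finitely generated. The group $\SL_3(\Z[t])$ is finitely generated by Suslin \cite{Su}, but has no finite presentation by Krsti\'c and McCool \cite{KM}. Bux, Mohammadi and Wortman \cite{BMW} showed for all $n\ge2$ that $\SL_n(\Z[t])$ is not of type $FP_{n-1}$. Goroff \cite{Go}, building on Wortman \cite{Wo} and on Cesa and Kelly \cite{CK}, showed that for $n=3$ this failure is visible in the rational cohomology of a subgroup of finite index.

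These results concern polynomial rings, and one might expect the obstruction to disappear when elements of the ring are inverted. This happens in Krull dimension one: $\SL_n(\F_q[t])$ is not of type $FP_{n-1}$, but each prime that is inverted raises the finiteness length by $n-1$ \cite{BKW}. We show that from dimension three on the obstruction is always present, and that it can be seen in rational cohomology without passing to a subgroup.

Throughout, $\G$ is a simply connected Chevalley group scheme with irreducible root system of rank $r\ge1$. The main example is $\SL_n$, with $r=n-1$.

\begin{theorem}\label{thm:main}
Let $R\subseteq S$ be finitely generated commutative rings, where $R$ has Krull dimension at least $3$. If $\G(R)\le\Gamma\le\G(S)$, then $H^r(\Gamma;\Q)$ is infinite dimensional. For $\G=\SL_n$, the same holds whenever $\SL_n(R)\le\Gamma\le\GL_n(S)$.
\end{theorem}

\begin{corollary}\label{cor:FP}
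Let $R$ be any commutative ring of Krull dimension at least $3$. Then $\G(R)$ is not of type $FP_r$. If $R$ is moreover a finitely generated subring of a field $K$, then no group between $\G(R)$ and $\G(K)$ is of type $FP_r$, and no group between $\SL_n(R)$ and $\GL_n(K)$ is of type $FP_{n-1}$, for any $n\geq 2$.
\end{corollary}

For example, the groups $\SL_3(\Z[t_1^{\pm1},\dots,t_k^{\pm1}])$ are finitely generated \cite{Su}, but for $k\ge2$ they are not finitely presented. If $x,y\in\mathbb{C}$ are algebraically independent, then no finitely presented subgroup of $\GL_3(\mathbb{C})$ contains $\SL_3(\Z[x,y])$.

The closest earlier results are in rank one. Bachmuth and Mochizuki \cite{BM1} treated $\SL_2$ over Laurent polynomial rings in several variables; see \cite{IS} for recent work on such rings. Rapinchuk asked whether the $R$-points of a reductive group, for $R$ a finitely generated domain, always lie in a finitely generated group of points over the fraction field. Abramenko \cite{Ab} showed that this fails for $\SL_2$ when $R=R_0[s,t]$ and $R_0$ has infinitely many non-associate primes. By Corollary~\ref{cor:FP}, it fails for $\SL_2$ whenever $\dim R\ge3$. In higher rank, the earlier results in degree $r$ that we know of, such as \cite{KM,BMW,Ga,We,Go}, rely on a polynomial ring or a ring with one place at infinity.

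Our construction also applies to the free metabelian group $M_n$ of rank $n$. Bachmuth and Mochizuki proved that $\Aut(M_3)$ is not finitely generated \cite{BM2} and that $\Aut(M_n)$ is finitely generated for $n\ge4$ \cite{BM3}. The problem list \cite{BMS} asks whether the latter groups are finitely presented.

\begin{theorem}\label{thm:metabelian}
For $n\ge3$, the group $\Aut(M_n)$ is not of type $FP_{n-2}$. In particular, $\Aut(M_4)$ is not finitely presented.
\end{theorem}

Theorem~\ref{thm:main} does not cover rings of dimension two. Bux and Wortman introduced the class of $m$-place rings, which includes $\Z[t]$ and $\Z[t,t^{-1}]$; we recall the definition in Section~\ref{sec:curves}. They asked whether $\SL_n$ over such a ring can be of type $FP_{m(n-1)}$ \cite[Question 2]{BW1}. Negative answers for particular families are given in \cite{BW1,BW2,BMW,Ga}. A separate short argument settles the general case.

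\begin{theorem}\label{thm:places}
If $R$ is an $m$-place ring and $n\ge2$, then $\SL_n(R)$ is not of type $FP_{m(n-1)}$.
\end{theorem}

All of these are upper bounds on finiteness length. We prove no new lower bounds.

\subsection{Outline of Paper}
From \cite{Wo,CK,Go} we take the use of top dimensional cochains on a Euclidean building, together with a spectral sequence. The idea that non-principal ideals on a divisor at infinity separate orbits appears, for trees, in \cite{BM1,Ab}. Simplices of nilpotent groups like ours occur in the Kac--Moody--Steinberg groups of \cite{EJ}.

The new difficulty is that we have no control of the cell stabilizers in $\Gamma$. We therefore use an auxiliary group that is not contained in $\Gamma$. It is generated by root elements with denominators, chosen so that all commutators are integral. A small instance is the commutator of
\[
\begin{pmatrix}1&9y/2\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\4ty/3&1\end{pmatrix},
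\]
which lies in $\SL_2(\Z[y,t])$. The denominators place many chambers in different $\Gamma$-orbits, while the commutators identify their faces.

Section~\ref{sec:prelim} recalls the facts about buildings that we need. Section~\ref{sec:singular} defines invariants of points of the building. Sections~\ref{sec:subgroups} and~\ref{sec:complex} construct the auxiliary group and a complex that carries many cycles. Section~\ref{sec:cocycles} constructs cocycles which detect them, and Section~\ref{sec:proof} deduces Theorem~\ref{thm:main}. The last two sections prove Theorems~\ref{thm:metabelian} and~\ref{thm:places}.

\section{Preliminaries}\label{sec:prelim}

For a root $\alpha$, let $x_\alpha(b)$ and $x_{-\alpha}(b)$ be the images of the upper and lower elementary matrices under the associated map $\SL_2\to\G$. A computation in $\SL_2$ shows that for invertible $b$,
\begin{equation}\label{eq:sl2}
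x_\alpha(b)=x_{-\alpha}(b^{-1})\,n_\alpha(b)\,x_{-\alpha}(b^{-1}),
\end{equation}
where $n_\alpha(b)$ normalizes the standard torus. We fix a closed embedding of $\G$ in a special linear group over $\Z$. We also fix an integer $d\ge1$ such that the entries of every $x_\alpha(b)$ are polynomials in $b$ of degree at most $d$.

Let $K$ be a field with a surjective valuation $w\colon K^\times\to\Z$ and valuation ring $\OO_w$. Let $X$ be the Euclidean building of $\G(K)$ \cite{BT}. It is a contractible simplicial complex of dimension $r$. Its standard apartment $\A$ is a real vector space on which the weights are linear forms, and the walls of $\A$ are the hyperplanes on which a root has a given integer value. We use the following properties.
\begin{enumerate}[i)]
\item $X=\G(K)\A$, and the normalizer of the standard torus preserves $\A$.
\item The element $x_\alpha(b)$ fixes $\xi\in\A$ if and only if $\alpha(\xi)+w(b)\ge0$.
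\item If $\xi$ and $g\xi$ lie in $\A$, then $g=nu$, where $n$ normalizes the standard torus and $u$ is a product of root elements that fix $\xi$.
\end{enumerate}
For $\G=\SL_n$, the vertices of $X$ are the homothety classes of $\OO_w$-lattices in $K^n$, and the action extends to $\GL_n(K)$.

Let $V=\bigoplus_\chi V_\chi$ be a representation of $\G$ on a free $\Z$-module of finite rank, decomposed into weight spaces. For $\xi\in\A$ and $\rho\in\mathbb{R}$, put
\[
\Lat(\xi,\rho)=\bigoplus_\chi\ \{c\in K\mid w(c)+\chi(\xi)\ge\rho\}\otimes V_\chi .
\]
The root elements that fix $\xi$ preserve this lattice, and $\Lat(n\xi,\rho)=n\Lat(\xi,\rho)$ for $n$ in the normalizer of the torus. By iii), the formula $\Lat(g\xi,\rho)=g\Lat(\xi,\rho)$ therefore extends $\Lat$ to all points of $X$.

Suppose that a group $\Gamma$ acts simplicially on $X$. Since $\dim X=r$, every $\Gamma$-invariant rational $r$-cochain $\Phi$ on $X$ is a cocycle. It defines a class
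\[
[\Phi]\in H^r_\Gamma(X;\Q)=H^r(\Gamma;\Q).
\]
If $F_*$ is a free resolution of $\Z$ over $\Z\Gamma$ and $f\colon F_*\to C_*(X)$ is an equivariant chain map preserving augmentations, then $\Phi\circ f$ represents $[\Phi]$. For equivariant homology we refer to \cite[Chapter VII]{Br}.

\section{Singular Points of the Building}\label{sec:singular}

Let $K$ be a finitely generated field. Put $B=\Z[y]$ if $K$ has characteristic $0$, and $B=\Z[z,y]$ if $K$ has characteristic $p>0$. We assume given a homomorphism $B[t]\to K$ that sends the variables to elements algebraically independent over the prime field. The image $\bar B$ of $B$ is thus $\Z[y]$ or $\F_p[z,y]$. We use the same symbols for elements of $B[t]$ and for their images.

\subsection{A Divisor at Infinity}
By a \emph{model} we mean a finitely generated subring $A\subseteq K$ with fraction field $K$, together with a prime element $\pi\in A$, such that
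\[
\bar B\subseteq A,\qquad \bar B\cap\pi A=0,\qquad t\in\pi^{-e}A^\times\ \text{ for some } e\ge1 .
\]

\begin{lemma}\label{lem:model}
Every finitely generated subring $S\subseteq K$ is contained in $A[1/\pi]$ for some model $(A,\pi)$.
\end{lemma}

\begin{proof}
Complete $t$ to a transcendence basis $t,s_1,\dots,s_k$ of $K$ over the fraction field of $\bar B$. The integral closure $A_0$ of $\bar B[s_1,\dots,s_k,t^{-1}]$ in $K$ is a finitely generated normal domain with fraction field $K$. Choose a prime $\mathfrak p$ of $A_0$ over $(t^{-1})$. It has height one and meets $\bar B$ in zero. Let $\pi\in A_0$ be a uniformizer of the localization at $\mathfrak p$.

Every nonzero element of $K$ has the form $\pi^ia/a'$ with $a,a'\in A_0\setminus\mathfrak p$. Write in this form $t$, finitely many generators of the ring $S$, and finitely many generators of the ideal $\mathfrak p$. Inverting all the elements $a,a'$ that occur gives the required ring $A$.
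\end{proof}

Fix a model. Let $w$ be the $\pi$-adic valuation and $X$ its building. Then $w(t)=-e$, and $w$ is zero on $\bar B\setminus\{0\}$.

\subsection{Points on the Divisor}\label{sec:choices}
By generic freeness \cite[Theorem 24.1]{Ma}, there is a nonzero $b_0\in\bar B$ such that $(A/\pi A)[1/b_0]$ is a free $\bar B[1/b_0]$-module. This module is nonzero, and hence faithfully flat.

Choose $\mu_0,\dots,\mu_r\in B$, none of which divides $b_0$ in $\bar B$, as follows. In characteristic $0$ they are distinct prime numbers. In characteristic $p$ they are monic polynomials in $\Z[z]$ with distinct irreducible reductions modulo $p$. In both cases they are non-associate primes of $B[t]$, and $\bar B/\mu_j\bar B=k_j[y]$ for a finite field $k_j$.

Let $N>\max(1,\deg_y b_0)$ be a large integer, and put
\[
L=\lfloor 2^N/(2N)\rfloor .
\]
There are at least $L$ monic irreducible polynomials of degree $N$ in $k_j[y]$. Choose $L$ of them and lift them to $B$. We take the lifts to have degree $N$ in $y$ and, in characteristic $p$, degree less than $\deg\mu_j$ in $z$. Let $I_j$ be the set of these lifts, and let $P_j$ be the additive subgroup of $B$ that they generate. Later we let $N$ tend to infinity with the $\mu_j$ fixed. The size of $I_j$ then grows exponentially, while the rank of $P_j$ is $O(N)$.

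Let $\beta\in I_j$. The maximal ideal $(\mu_j,\beta)$ of $\bar B$ contains none of the elements
\begin{equation}\label{eq:units}
b_0,\qquad y-1,\qquad \mu_i\ \ (i\ne j),\qquad \beta'\in I_j\setminus\{\beta\}.
\end{equation}
By faithful flatness, some prime of $A$ containing $\pi$ lies over this ideal. Choose one, and let $A_{j,\beta}$ be the localization of $A$ at it. The elements \eqref{eq:units} are units of $A_{j,\beta}$. By flatness, $\pi,\mu_j,\beta$ is a regular sequence in its maximal ideal.

We call a point of $X$ \emph{regular at $(j,\beta)$} if it lies in
\[
\G(A_{j,\beta}[1/\pi])\,\A,
\]
and \emph{singular at $(j,\beta)$} otherwise. Both properties are preserved by $\G(A_{j,\beta}[1/\pi])$. For $\G=\SL_n$ they are preserved by $\GL_n(A_{j,\beta}[1/\pi])$ as well, because diagonal matrices preserve $\A$.

The next lemma is where dimension three is used.

\begin{lemma}\label{lem:singular}
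Let $\beta,\beta'\in I_j$, let $c$ be a unit of $A_{j,\beta}[1/\pi]$, and let $\alpha$ be a root. Suppose that $\xi\in\A$ satisfies $\alpha(\xi)+w(c)\le0$. Then $x_\alpha(c\beta'/\mu_j)\,\xi$ is singular at $(j,\beta)$ if and only if $\beta'=\beta$ and $\alpha(\xi)+w(c)<0$.
\end{lemma}

\begin{proof}
Write $D=A_{j,\beta}$ and $D'=D[1/\pi]$. Since $\pi$ is prime, $D'\cap\OO_w=D$, and $c=\pi^mc_0$ with $c_0\in D^\times$. Put $b=c\beta'/\mu_j$ and $\eta=x_\alpha(b)\xi$. Note that $w(b)=m$.

If $\alpha(\xi)+m=0$, then $\eta=\xi$ is regular. If $\beta'\ne\beta$, then $b^{-1}\in D'$. The element $x_{-\alpha}(b^{-1})$ fixes $\xi$, so \eqref{eq:sl2} gives $\eta\in x_{-\alpha}(b^{-1})\A$. Thus $\eta$ is again regular.

Suppose now that $\beta'=\beta$ and $\alpha(\xi)+m<0$. For a representation $V$, a point $\zeta\in X$ and $\rho\in\mathbb R$, consider the $D$-module
\[
E(\zeta,\rho)=\Lat(\zeta,\rho)\cap(D'\otimes V).
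\]
It is free when $\zeta\in\A$, and therefore whenever $\zeta$ is regular. We will find $V$ and $\rho$ for which $E(\eta,\rho)$ is not free.

The root $\alpha$ is simple for some choice of positive roots. Let $\omega$ be the corresponding fundamental weight, and let $V$ be the Weyl module of highest weight $\omega$. Then $V'=V_\omega\oplus V_{\omega-\alpha}$ has a basis $e_1,e_2$ of weight vectors with $x_\alpha(b)e_1=e_1$ and $x_\alpha(b)e_2=e_2+be_1$. The sum of the other weight spaces is also invariant under $x_\alpha(b)$. Hence the part $E'$ of $E(\eta,\rho)$ lying in $K\otimes V'$ is a direct summand.

Take $\rho=(\omega-\alpha)(\xi)$ and $l=\lceil-\alpha(\xi)\rceil$, so that $l>m$. The $V'$-part of $\Lat(\xi,\rho)$ is $\pi^l\OO_we_1\oplus\OO_we_2$. Therefore
\[
E'=\{ue_1+ve_2\mid u\in D',\ v\in D,\ w(u-bv)\ge l\}.
\]
These conditions force $u=cu'$ with $u'\in D$, and they then say exactly that
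\[
\mu_ju'-\beta v\in\pi^{l-m}D .
\]
So $E'$ is isomorphic to the kernel of $(\pi^{l-m},\mu_j,\beta)\colon D^3\to D$. The cokernel of this map has projective dimension $3$, since it is the quotient of a Noetherian local ring by a regular sequence of length $3$. It follows that $E'$ is not projective, and so $E(\eta,\rho)$ is not free.
\end{proof}

\section{A Sequence of Subgroups of $\G(B[t])$}\label{sec:subgroups}

Let $\alpha_1,\dots,\alpha_r$ be the simple roots, and let $\alpha_0$ be the negative of the highest root. Put $t_0=t$ and $t_1=\dots=t_r=1$, and put $\nu_j=\prod_{i\ne j}\mu_i$. For $0\le j\le r$ we define a homomorphism
\[
u_j\colon P_j\to\G\bigl(B[t][1/(\mu_0\cdots\mu_r)]\bigr),\qquad
u_j(\beta)=x_{\alpha_j}\!\left(t_j\,(y-1)\,\nu_j^{2d}\,\frac{\beta}{\mu_j}\right).
\]
The factor $y-1$ matters only in Section~\ref{sec:metabelian}.

Let $P=P_0\oplus\dots\oplus P_r$. Let $\Lambda$ be the subgroup of $\G\bigl(B[t][1/(\mu_0\cdots\mu_r)]\bigr)\times P$ generated by the pairs $(u_j(\beta),\beta)$, where $\beta$ lies in the $j$th summand and $0\le j\le r$. The second projection is a surjection
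\[
\varepsilon=(\varepsilon_0,\dots,\varepsilon_r)\colon\Lambda\to P,
\]
whose kernel we call $\Lambda'$. The group $\Lambda$ acts on $X$ through its first projection. We use the same projection to regard $\Lambda'$ as a group of matrices. Both groups depend on $N$.

Let $\G(B[t],y-1)$ denote the kernel of reduction modulo $y-1$ on $\G(B[t])$.

\begin{lemma}\label{lem:integral}
For $\lambda\in\Lambda$ and $0\le j\le r$, the matrix component of $\lambda$ lies in
\[
\G(B[t][1/\nu_j])\cdot u_j(\varepsilon_j(\lambda)).
\]
Moreover, $\Lambda'\le\G(B[t],y-1)$.
\end{lemma}

\begin{proof}
Write $\lambda$ as a word in the generators, and move all letters of index $j$ to the right. The matrix component becomes a product of conjugates $vuv^{-1}$, followed by $u_j(\varepsilon_j(\lambda))$. Here $v\in u_j(P_j)$, and $u\in u_i(P_i)$ for some $i\ne j$. The entries of $u-1$ lie in $\mu_j^{2d}B[t][1/\nu_j]$, and those of $v^{\pm1}$ lie in $\mu_j^{-d}B[t]$. So $vuv^{-1}=1+v(u-1)v^{-1}$ has entries in $B[t][1/\nu_j]$. This proves the first statement.

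Consequently an element of $\Lambda'$ has entries in $\bigcap_jB[t][1/\nu_j]$. This ring is $B[t]$, by unique factorization. Finally, every $u_j(\beta)$ becomes the identity on setting $y=1$.
\end{proof}

For a proper subset $J\subset\{0,\dots,r\}$, let $\Lambda_J\le\Lambda$ be generated by the generators with index in $J$. In particular $\Lambda_\varnothing$ is trivial.

\begin{lemma}\label{lem:nilpotent}
There is a constant $C$, independent of $N$, such that $\dim H_q(U;\Q)\le N^C$ for every proper $J$, every subgroup $U\le\Lambda_J$ and every $q\le r$.
\end{lemma}

\begin{proof}
The roots $\alpha_j$ with $j\in J$ are linearly independent, so they lie in a common positive system. Hence $\Lambda_J$ is nilpotent, of class at most a number $s$ that depends only on $\G$. It has $k=O(N)$ generators. So $U$ is a finitely generated nilpotent group of Hirsch length $h\le k+k^2+\dots+k^s$. The Lyndon--Hochschild--Serre spectral sequence, applied along a series with cyclic factors, gives $\dim H_q(U;\Q)\le\binom hq$.
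\end{proof}

\section{Construction of a $\Lambda'$-complex}\label{sec:complex}

Consider the Euclidean simplex
\[
\Delta=\{\xi\in\A\mid \alpha_j(\xi)+w(t_j)\le0\ \text{ for } 0\le j\le r\}.
\]
It is a chamber dilated by the factor $e$, and so it is a finite union of chambers. Let $W_j$ be the facet on which $\alpha_j+w(t_j)$ vanishes. The group $u_j(P_j)$ fixes $W_j$ pointwise. For $\xi\in\Delta$, the set $J(\xi)=\{j\mid \xi\in W_j\}$ is a proper subset of $\{0,\dots,r\}$.

Let $\widehat Y$ be the quotient of $\Lambda\times\Delta$ in which $(\lambda,\xi)$ and $(\lambda',\xi)$ are identified when $\lambda^{-1}\lambda'\in\Lambda_{J(\xi)}$. This is an $r$-dimensional $\Lambda$-complex whose cells are the copies of the faces of $\Delta$. The stabilizer of a cell fixes it pointwise and is conjugate to some $\Lambda_J$. There is an equivariant cellular map
\[
\psi\colon\widehat Y\to X,\qquad \psi(\lambda,\xi)=\lambda\xi .
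\]

The $\Lambda'$-orbits of copies of the face $\bigcap_{j\in J}W_j$ are indexed by
\[
\Lambda'\backslash\Lambda/\Lambda_J=\bigoplus_{i\notin J}P_i .
\]
Thus $\Lambda'\backslash\widehat Y$ is the join $P_0*\dots*P_r$ of the discrete sets $P_j$. Consider the finite subcomplex
\[
Q=I_0*\dots*I_r,
\]
and let $Y$ be its preimage in $\widehat Y$. Then $Y$ is a $\Lambda'$-complex with quotient $Q$. We will not need any connectivity property of $Y$.

\begin{proposition}\label{prop:cycles}
Let $b_N$ be the rank of the natural map $H_r^{\Lambda'}(Y;\Q)\to H_r(Q;\Q)$. Then $b_N\to\infty$ as $N\to\infty$.
\end{proposition}

\begin{proof}
We use the spectral sequence \cite[VII.7--8]{Br}
\[
E^1_{pq}=\bigoplus_{\sigma}H_q(\Lambda'_\sigma;\Q)\ \Longrightarrow\ H^{\Lambda'}_{p+q}(Y;\Q),
\]
where $\sigma$ runs over one lift of each $p$-cell of $Q$. We have $E^2_{r,0}=H_r(Q;\Q)$, and the image of the natural map is the subspace $E^\infty_{r,0}$. Since $Q$ is a join of $r+1$ sets of size $L$, the dimension of $E^2_{r,0}$ is $(L-1)^{r+1}$.

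The remaining differentials from this position land in subquotients of $E^1_{r-k,k-1}$, for $2\le k\le r$. The complex $Q$ has at most $2^{r+1}L^{r-1}$ cells of dimension at most $r-2$. Lemma~\ref{lem:nilpotent} now gives
\[
b_N\ge(L-1)^{r+1}-2^{r+1}L^{r-1}N^C .
\]
The right side tends to infinity, because $L$ grows exponentially in $N$.
\end{proof}

\section{A Family of Cocycles}\label{sec:cocycles}

In this section, $\Gamma$ is any group equipped with homomorphisms
\begin{equation}\label{eq:setup}
\G(B[t],y-1)\longrightarrow\Gamma\longrightarrow\G(A[1/\pi])
\end{equation}
whose composite is induced by $B[t]\to K$. For $\G=\SL_n$, we allow the last group to be $\GL_n(A[1/\pi])$. Then $\Gamma$ acts on $X$ and preserves singularity at every $(j,\beta)$. Lemma~\ref{lem:integral} provides a homomorphism $\Lambda'\to\Gamma$, with respect to which $\psi\colon Y\to X$ is equivariant.

The $r$-cells of $Q$ are indexed by the tuples $\bb=(\beta_0,\dots,\beta_r)\in I_0\times\dots\times I_r$. For each tuple choose $\lambda_\bb\in\Lambda$ with $\varepsilon(\lambda_\bb)=\bb$.

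\begin{lemma}\label{lem:pattern}
Let $\xi\in\Delta$ and $\beta\in I_j$. The point $\lambda_\bb\,\xi$ is singular at $(j,\beta)$ if and only if $\beta_j=\beta$ and $\xi\notin W_j$.
\end{lemma}

\begin{proof}
The element $\nu_j$ is a unit of $A_{j,\beta}$. By Lemma~\ref{lem:integral}, we may therefore replace $\lambda_\bb$ by $u_j(\beta_j)$. Now apply Lemma~\ref{lem:singular} with $c=t_j(y-1)\nu_j^{2d}$, for which $w(c)=w(t_j)$.
\end{proof}

The facets $W_1,\dots,W_r$ have only the origin of $\A$ in common. Near the origin, $\Delta$ agrees with a Weyl chamber. So exactly one chamber $\Ch\subseteq\Delta$ contains the origin. Each of the other $r$ vertices of $\Ch$ lies on all but one of $W_1,\dots,W_r$, and different vertices omit different facets.

\begin{lemma}\label{lem:orbits}
Suppose that $\gamma\lambda_\bb\Ch=\lambda_{\bb'}\Ch'$, where $\gamma\in\Gamma$ and $\Ch'$ is a chamber in $\Delta$. Then $\bb'=\bb$ and $\Ch'=\Ch$, and $\gamma$ fixes $\lambda_\bb\Ch$ pointwise.
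\end{lemma}

\begin{proof}
For each $j$, some vertex of $\Ch$ lies outside $W_j$. By Lemma~\ref{lem:pattern}, the chamber $\lambda_\bb\Ch$ has a vertex that is singular at $(j,\beta_j)$. The same must be true of $\lambda_{\bb'}\Ch'$, and so $\beta'_j=\beta_j$.

By the same lemma, the map $\lambda_\bb^{-1}\gamma\lambda_\bb\colon\Ch\to\Ch'$ preserves the set $J(\xi)$ of each vertex $\xi$. Hence it fixes the origin, which gives $\Ch'=\Ch$. Distinct vertices of $\Ch$ have distinct sets $J(\xi)$, so all of them are fixed.
\end{proof}

Orient $\Delta$, and orient its chambers accordingly. Let $\Phi_\bb$ be the $r$-cochain on $X$ that takes the value $1$ on every oriented chamber $\gamma\lambda_\bb\Ch$ with $\gamma\in\Gamma$, and the value $0$ on chambers outside this orbit. By Lemma~\ref{lem:orbits} it is well defined. It is $\Gamma$-invariant by construction.

\begin{proposition}\label{prop:cocycles}
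The classes $[\Phi_\bb]$ span a subspace of $H^r(\Gamma;\Q)$ of dimension at least $b_N$. Every chamber in the support of $\Phi_\bb$ has a vertex that is singular at $(0,\beta_0)$.
\end{proposition}

\begin{proof}
The second statement follows from Lemma~\ref{lem:pattern}. For the first, note that $\psi$ sends the cell $\{\lambda_{\bb'}\}\times\Delta$ to the sum of the chambers $\lambda_{\bb'}\Ch'$ with $\Ch'\subseteq\Delta$. By Lemma~\ref{lem:orbits}, the value of $\Phi_\bb$ on this sum is $1$ if $\bb'=\bb$, and $0$ otherwise. So the $\Lambda'$-invariant cochain $\psi^*\Phi_\bb$ is the pullback of the indicator function of the cell $\bb$ of $Q$.

These indicator functions span $H^r(Q;\Q)$. Hence the images of the classes $[\Phi_\bb]$ under
\[
H^r(\Gamma;\Q)=H^r_\Gamma(X;\Q)\longrightarrow H^r_{\Lambda'}(Y;\Q)
\]
span the image of $H^r(Q;\Q)\to H^r_{\Lambda'}(Y;\Q)$. The latter map is dual to the map in Proposition~\ref{prop:cycles}, so its rank is $b_N$.
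\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a minimal prime $\mathfrak q$ of $R$ with $\dim R/\mathfrak q\ge3$. Since $\mathfrak q$ is minimal and $R\subseteq S$, some prime $\mathfrak q'$ of $S$ lies over it. Let $K$ be the fraction field of $S/\mathfrak q'$.

The finitely generated domain $R/\mathfrak q$ has transcendence degree at least $2$ over the prime field if its characteristic is $0$, and at least $3$ otherwise. So there is a homomorphism $B[t]\to R$ for which the images of the variables in $K$ are algebraically independent. Lemma~\ref{lem:model} gives a model with $S/\mathfrak q'\subseteq A[1/\pi]$. The map $\G(B[t])\to\G(R)\le\Gamma$ and reduction modulo $\mathfrak q'$ now provide homomorphisms as in \eqref{eq:setup}.

By Proposition~\ref{prop:cocycles}, we have $\dim H^r(\Gamma;\Q)\ge b_N$ for all large $N$. Proposition~\ref{prop:cycles} completes the proof.
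\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:FP}]
A group of type $FP_r$ with $r\geq1$ is finitely generated and has finite dimensional rational cohomology in degree $r$.

If $\G(R)$ is finitely generated, then it equals $\G(R_0)$ for a finitely generated subring $R_0\subseteq R$. Looking at a root subgroup shows that $R=R_0$, so Theorem~\ref{thm:main} applies with $S=R$. Similarly, a finitely generated group between $\G(R)$ and $\G(K)$ lies in $\G(S)$ for some finitely generated ring $S$ with $R\subseteq S\subseteq K$. The case of $\GL_n$ is the same.
\end{proof}

\begin{remark}
When $\SL_2(R)\le\Gamma\le\SL_2(S)$, our classes are pulled back from the graph $\Gamma\backslash X$, which therefore has infinite first Betti number. Since $\Gamma$ maps onto $\pi_1(\Gamma\backslash X)$ \cite[I.5.4]{Se}, it has a free quotient of infinite rank. Free quotients of $\SL_2$ over polynomial rings were found by Grunewald, Mennicke and Vaserstein \cite{GMV}.
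\end{remark}

\section{Automorphisms of Free Metabelian Groups}\label{sec:metabelian}

Fix $n\ge3$, and put $r=n-2$ and $\G=\SL_{n-1}$. Let $R=\Z[s_1^{\pm1},\dots,s_n^{\pm1}]$ be the group ring of the abelianization of $M_n$, and let $K$ be its fraction field. Let $\partial$ be the row $(s_1-1,\dots,s_n-1)$. The Magnus embedding identifies the commutator subgroup of $M_n$ with the $R$-module
\[
M'=\ker(\partial\colon R^n\to R).
\]
The group $\Aut(M_n)$ acts on $R$ by monomial substitutions, through $\GL_n(\Z)$, and it acts semilinearly on $M'$. Let $\Gamma=\IA(M_n)$ be the kernel of $\Aut(M_n)\to\GL_n(\Z)$. Bachmuth \cite{Ba} proved that
\[
\Gamma\cong\{g\in\GL_n(R)\mid\partial g=\partial\},
\]
with the action on $M'$ given by restriction.

We take $y=s_n$ and $t=s_1^{-1}$, and use the model
\[
A=\Z[s_1,s_2^{\pm1},\dots,s_n^{\pm1},(s_n-1)^{-1}],\qquad \pi=s_1 .
\]
In Section~\ref{sec:choices} we may take $b_0=y(y-1)$, and we let $A_{j,\beta}$ be the localization at the prime ideal $(\pi,\mu_j,\beta)$.

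Since $s_n-1$ is a unit of $A$, projection to the first $n-1$ coordinates identifies $M'\otimes_RA[1/\pi]$ with $A[1/\pi]^{n-1}$. This gives a homomorphism $\Gamma\to\GL_{n-1}(A[1/\pi])$. In the other direction, let $\partial'=(s_1-1,\dots,s_{n-1}-1)$. Then
\[
g\longmapsto\begin{pmatrix}g&0\\(y-1)^{-1}\partial'(1-g)&1\end{pmatrix}
\]
is a homomorphism $\G(B[t],y-1)\to\Gamma$. These two maps satisfy the requirement in \eqref{eq:setup}. In particular, $H^{n-2}(\IA(M_n);\Q)$ is infinite dimensional.

The full automorphism group does not preserve $w$, so one more step is needed. For a finite spanning set $\Sigma\subset K^{n-1}$, let $X(\Sigma)$ be the full subcomplex of $X$ on the classes of the lattices
\[
\sum_{v\in\Sigma}\pi^{k_v}\OO_wv,\qquad k_v\in\Z .
\]
These are the membranes of Keel and Tevelev \cite{KT}. Taking the additional exponents to be large shows that $X(\Sigma)\subseteq X(\Sigma')$ when $\Sigma\subseteq\Sigma'$. We include the standard proof of the following fact.

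\begin{lemma}\label{lem:membrane}
The complex $X(\Sigma)$ is contractible.
\end{lemma}

\begin{proof}
The lattices in question are closed under sums and under scaling. Fix one of them, $\Lat_*$. Represent each vertex by the lattice that is contained in $\Lat_*$ but not in $\pi\Lat_*$. The simplices are then the chains $\Lat_0\subset\dots\subset\Lat_i$ of representatives with $\pi\Lat_i\subseteq\Lat_0$.

Let $X_k$ be the full subcomplex on the representatives that contain $\pi^k\Lat_*$. For $k\ge1$, the map $\theta(\Lat)=\Lat+\pi^{k-1}\Lat_*$ retracts $X_k$ onto $X_{k-1}$. For a simplex of $X_k$ as above, we have $\pi\theta(\Lat_i)\subseteq\Lat_0$. So each chain
\[
\Lat_0\subseteq\dots\subseteq\Lat_a\subseteq\theta(\Lat_a)\subseteq\dots\subseteq\theta(\Lat_i)
\]
spans a simplex of $X_k$. These simplices give a homotopy from the identity to $\theta$. Since $X_0$ is a point and $X(\Sigma)=\bigcup_kX_k$, the lemma follows.
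\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metabelian}]
Suppose that $\Z$ has a free resolution $F_*$ over $\Z\Aut(M_n)$ with finite bases in degrees $0,\dots,r$. Choose finite sets $\Sigma_0\subseteq\dots\subseteq\Sigma_r\subset M'$, each spanning $K^{n-1}$, with the following property. Whenever a translate $g\sigma'$ of a basis element occurs in the boundary of a basis element of degree $i$, we have $g\Sigma_{i-1}\subseteq\Sigma_i$.

To a translate $g\sigma$ of a basis element of degree $i\le r$, assign the subcomplex $X(g\Sigma_i)$. This assignment is compatible with boundaries. It is $\Gamma$-equivariant because $\Gamma$ acts $K$-linearly. The modules $F_i$ are free over $\Z\Gamma$. Using Lemma~\ref{lem:membrane} and induction on $i$, we obtain a $\Gamma$-equivariant augmentation preserving chain map $f\colon F_*\to C_*(X)$ in degrees at most $r$, with $f(g\sigma)$ supported in $X(g\Sigma_i)$. Since $X$ has no nonzero $r$-cycles, $f$ extends by zero to all degrees.

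Choose a nonzero $h\in R$ that annihilates $M'/(Rv_1+\dots+Rv_{n-1})$ for every basis $v_1,\dots,v_{n-1}$ of $K^{n-1}$ contained in $\Sigma_r$. Only now do we make the choices of Section~\ref{sec:choices}. Let the primes $\mu_j$ divide no nonzero coefficient of $h$. Let $N$ be so large that $b_N>0$ and that the Newton polytope of $h$ contains at most $N$ lattice points.

We claim that $g(h)$ is a unit of $A_{j,\beta}[1/\pi]$, for every $g\in\Aut(M_n)$ and every $(j,\beta)$. The Laurent polynomial $g(h)$ has the same coefficients as $h$, and its Newton polytope contains the same number of lattice points. Let $h_0$ be the coefficient of the lowest power of $s_1$ in $g(h)$. It is nonzero modulo $\mu_j$. If it were divisible by $\beta(s_n)$ modulo $\mu_j$, then two of its monomials would have ratio $s_n^k$ with $k\ge N$. The Newton polytope of $g(h)$ would then contain at least $N+1$ lattice points. So $h_0\notin(\pi,\mu_j,\beta)$, which proves the claim.

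By Nakayama's lemma, each vertex of $X(g\Sigma_r)$ is represented by a lattice with a basis $\pi^{k_1}g(v_1),\dots,\pi^{k_{n-1}}g(v_{n-1})$, where $v_i\in\Sigma_r$. The element $g(h)$ annihilates $M'/\sum_iRg(v_i)$. By the claim, the vectors $g(v_i)$ form a basis of $A_{j,\beta}[1/\pi]^{n-1}$. Hence the vertex is regular at every $(j,\beta)$.

The second statement of Proposition~\ref{prop:cocycles} now gives $\Phi_\bb\circ f=0$ for all $\bb$. So all the classes $[\Phi_\bb]$ vanish. This contradicts the first statement of that proposition, since $b_N>0$.
\end{proof}

\section{Rings of Functions on Curves}\label{sec:curves}

We recall the definition from \cite{BW1}. Let $Z$ be an irreducible smooth projective curve over an algebraically closed field $k$. Let $S_1,\dots,S_m$ be disjoint nonempty finite sets of closed points of $Z$. A unital subring $R\subseteq k(Z)$ that contains a nonconstant function is an \emph{$m$-place ring} if
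\begin{enumerate}[i)]
\item the elements of $R$ have no poles outside $S_1\cup\dots\cup S_m$, and
\item an element of $R$ with a pole at one point of $S_i$ has a pole at every point of $S_i$.
\end{enumerate}

Like Gandini \cite{Ga}, we compare the dimension of a complex with the size of subgroups acting on it. The following lemma lets us do so with no finiteness assumption on stabilizers.

\begin{lemma}\label{lem:fixed}
Let $\Gamma$ be a group of type $FP_D$ acting on a contractible cell complex $X$ of dimension $D$, such that the stabilizer of each cell fixes it pointwise. Then there is a finite set $\mathcal V$ of vertices with the following property. For every homomorphism $H=\Z^{D+1}\to\Gamma$ and every prime $\ell$, some element of $H\setminus\ell H$ fixes a vertex in $\Gamma\mathcal V$.
\end{lemma}

\begin{proof}
Take a free resolution $F_*$ of $\Z$ over $\Z\Gamma$ that is finitely generated in degrees at most $D$. An equivariant augmentation preserving chain map $F_*\to C_*(X)$ has image in $C_*(X')$, for some invariant subcomplex $X'$ with finitely many orbits of cells. Let $\mathcal V$ represent the orbits of vertices of $X'$.

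Suppose that the $H$-stabilizer of every cell of $X'$ lies in $\ell H$. Let $F'_*$ and $F''_*$ be free resolutions of $\Z$ for $H$ and for $H/\ell H$. The complex $F''_*$ is acyclic, and the cell stabilizers act trivially on it. So we can construct an $H$-equivariant augmentation preserving chain map $C_*(X')\to F''_*$, one orbit of cells at a time. The composite
\[
F'_*\to F_*\to C_*(X')\to F''_*
\]
induces the inflation map $H^*(H/\ell H;\F_\ell)\to H^*(H;\F_\ell)$, and it is zero in degree $D+1$. But the cup product of the $D+1$ coordinate characters inflates to a nonzero class. This contradiction shows that some element of $H\setminus\ell H$ fixes a cell of $X'$, and hence a vertex of $X'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:places}]
We may discard those $S_i$ on which no element of $R$ has a pole, since lowering $m$ strengthens the conclusion. Choose a point in each remaining $S_i$, and let $w_i$ be the order of vanishing at that point. If $a,a'\in R$ and $s$ is large, then $a^s+a'$ has a pole wherever $a$ or $a'$ does. So there is $t\in R$ with $w_i(t)<0$ for all $i$.

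Put $D=m(n-1)$, and suppose that $\Gamma=\SL_n(R)$ is of type $FP_D$. Apply Lemma~\ref{lem:fixed} to the product of the buildings of $w_1,\dots,w_m$. Vertex stabilizers are bounded. Hence there is an integer $c\ge0$ such that every entry $a$ of every matrix fixing a vertex of $\mathcal V$ satisfies $w_i(a)\ge-c$ for all $i$.

Let $H$ be the additive group of integer polynomials spanned by $T^{c+1},\dots,T^{c+D+1}$. Map it to $\Gamma$ by sending $h$ to the elementary matrix $e_{12}(h(t))$. Let $\ell$ be the characteristic of $k$ if this is positive, and let $\ell=2$ otherwise. The lemma gives $h\notin\ell H$ such that a $\Gamma$-conjugate $u$ of $e_{12}(h(t))$ fixes a vertex of $\mathcal V$.

The polynomial $h$ is nonzero over $k$, so $w_i(h(t))\le-c-1$ for all $i$. The matrix $u-1$ is nonzero and has entries in $h(t)R$. Write a nonzero entry as $h(t)a$ with $a\in R$. Then $w_i(a)\ge1$ for all $i$. By i) and ii), the function $a$ has no poles, so it is constant. Since it has a zero, $a=0$. This is a contradiction.
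\end{proof}

\begin{thebibliography}{BMW}

\bibitem[Ab]{Ab} P. Abramenko, \emph{On finite and elementary generation of $SL_2(R)$}, arXiv:0808.1095.

\bibitem[Ba]{Ba} S. Bachmuth, \emph{Automorphisms of free metabelian groups}, Trans. Amer. Math. Soc. \textbf{118} (1965), 93--104.

\bibitem[BM1]{BM1} S. Bachmuth and H. Y. Mochizuki, \emph{$E_2\neq SL_2$ for most Laurent polynomial rings}, Amer. J. Math. \textbf{104} (1982), 1181--1189.

\bibitem[BM2]{BM2} S. Bachmuth and H. Y. Mochizuki, \emph{The nonfinite generation of $\mathrm{Aut}(G)$, $G$ free metabelian of rank $3$}, Trans. Amer. Math. Soc. \textbf{270} (1982), 693--700.

\bibitem[BM3]{BM3} S. Bachmuth and H. Y. Mochizuki, \emph{$\mathrm{Aut}(F)\to\mathrm{Aut}(F/F'')$ is surjective for free group $F$ of rank $\ge4$}, Trans. Amer. Math. Soc. \textbf{292} (1985), 81--101.

\bibitem[BMS]{BMS} G. Baumslag, A. G. Myasnikov and V. Shpilrain, \emph{Open problems in combinatorial group theory. Second edition}, Contemp. Math. \textbf{296} (2002), 1--38.

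\bibitem[Br]{Br} K. S. Brown, \emph{Cohomology of Groups}, Springer, 1982.

\bibitem[BT]{BT} F. Bruhat and J. Tits, \emph{Groupes r\'eductifs sur un corps local I}, Publ. Math. IH\'ES \textbf{41} (1972), 5--251.

\bibitem[BKW]{BKW} K.-U. Bux, R. K\"ohl and S. Witzel, \emph{Higher finiteness properties of reductive arithmetic groups in positive characteristic: the rank theorem}, Ann. of Math. \textbf{177} (2013), 311--366.

\bibitem[BMW]{BMW} K.-U. Bux, A. Mohammadi and K. Wortman, \emph{$SL_n(\Z[t])$ is not $FP_{n-1}$}, Comment. Math. Helv. \textbf{85} (2010), 151--164.

\bibitem[BW1]{BW1} K.-U. Bux and K. Wortman, \emph{A geometric proof that $SL_2(\Z[t,t^{-1}])$ is not finitely presented}, Algebr. Geom. Topol. \textbf{6} (2006), 839--852.

\bibitem[BW2]{BW2} K.-U. Bux and K. Wortman, \emph{Finiteness properties of arithmetic groups over function fields}, Invent. Math. \textbf{167} (2007), 355--378.

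\bibitem[CK]{CK} M. Cesa and B. Kelly, \emph{$H^2(SL_3(\Z[t]);\Q)$ is infinite dimensional}, preprint, 2015.

\bibitem[EJ]{EJ} M. Ershov and A. Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. \textbf{179} (2010), 303--347.

\bibitem[Ga]{Ga} G. Gandini, \emph{Bounding the homological finiteness length}, Bull. Lond. Math. Soc. \textbf{44} (2012), 1209--1214.

\bibitem[Go]{Go} M. Goroff, \emph{An infinite dimensional virtual cohomology group of $SL_3(\Z[t])$}, arXiv:2107.13626.

\bibitem[GMV]{GMV} F. Grunewald, J. Mennicke and L. Vaserstein, \emph{On the groups $SL_2(\Z[x])$ and $SL_2(k[x,y])$}, Israel J. Math. \textbf{86} (1994), 157--193.

\bibitem[IS]{IS} V. Ionin and A. Semidetnov, \emph{An explicit non-elementary matrix over a bivariate Laurent polynomial ring}, arXiv:2609.04275.

\bibitem[KT]{KT} S. Keel and J. Tevelev, \emph{Geometry of Chow quotients of Grassmannians}, Duke Math. J. \textbf{134} (2006), 259--311.

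\bibitem[KM]{KM} S. Krsti\'c and J. McCool, \emph{Presenting $GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra \textbf{141} (1999), 175--183.

\bibitem[Ma]{Ma} H. Matsumura, \emph{Commutative Ring Theory}, Cambridge University Press, 1986.

\bibitem[Na]{Na} H. Nagao, \emph{On $GL(2,K[x])$}, J. Inst. Polytech. Osaka City Univ. Ser. A \textbf{10} (1959), 117--121.

\bibitem[Se]{Se} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem[Su]{Su} A. A. Suslin, \emph{On the structure of the special linear group over polynomial rings}, Math. USSR-Izv. \textbf{11} (1977), 221--238.

\bibitem[We]{We} M. Wendt, \emph{On homotopy invariance for homology of rank two groups}, J. Pure Appl. Algebra \textbf{216} (2012), 2291--2301.

\bibitem[Wo]{Wo} K. Wortman, \emph{An infinitely generated virtual cohomology group for noncocompact arithmetic groups over function fields}, Groups Geom. Dyn. \textbf{10} (2016), 91--115.

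\end{thebibliography}

\end{document}
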